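\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\hb}{\mathsf h}
\newcommand{\cb}{\mathsf c}
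\newcommand{\ho}{\mathsf H}
\newcommand{\co}{\mathsf C}
\newcommand{\db}{\mathsf d}
\newcommand{\eb}{\mathsf e}
\newcommand{\so}{\mathsf S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bt}{\boldsymbol\tau}

\title{Conformal embedding of planar maps with active spanning trees\\ and SLE-decorated Liouville quantum gravity for $\kappa>8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that infinite planar maps decorated by an active spanning tree with bending energy converge under the Tutte embedding to $\gamma$-Liouville quantum gravity. The Peano curve of the tree converges to space-filling $\SLE_\kappa$ with $\kappa=16/\gamma^2$, and random walk on the map converges, in the quenched sense, to Brownian motion modulo time change. This holds for all parameters for which Gwynne, Kassel, Miller and Wilson proved peanosphere convergence, and so covers every $\kappa>8$. We deduce it from a general theorem, valid for every $\gamma\in(0,2)$: if the word encoding a tree-decorated map is a one-sided factor of an i.i.d.\ sequence with finite mean coding length, then peanosphere convergence implies the quenched invariance principle.
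\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A planar map with a distinguished spanning tree is encoded by a word in four letters, or equivalently by a walk in $\Z^2$ \cite{Mul,She}. In the continuum, a $\gamma$-Liouville quantum gravity (LQG) surface with a space-filling $\SLE_\kappa$ curve, $\kappa=16/\gamma^2$, is encoded by a correlated planar Brownian motion \cite{DMS}. When the walk scales to the Brownian motion, the maps are said to converge in the \emph{peanosphere sense}. Gwynne, Kassel, Miller and Wilson \cite{GKMW} proved such convergence for maps decorated by an \emph{active spanning tree with bending energy}. This two-parameter model extends the active spanning trees of \cite{KW} and reaches every $\kappa>8$.

Peanosphere convergence gives no direct control of the conformal structure of the map. A stronger conjecture, recalled in \cite[\S~1.1]{GKMW}, is that when the map is drawn in the plane by a discrete conformal embedding, its vertex measure converges to the LQG measure and its Peano curve converges to SLE. We prove this conjecture for the Tutte embedding, in the infinite-volume setting of \cite{GKMW} and for all the parameters in the two main theorems of that paper.

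Convergence under a conformal embedding was first obtained by Gwynne, Miller and Sheffield \cite{GMS-tutte,GMS-rw} for mated-CRT maps, which are built from the continuum Brownian motion. Among combinatorial models, Holden and Sun \cite{HS} treated uniform triangulations under the Cardy embedding ($\gamma=\sqrt{8/3}$). Holden \cite{Hol} treated maps with a uniform spanning tree under the Tutte embedding ($\gamma=\sqrt2$), and Holden and Yu \cite{HY} extended this to circle packing and uniformization. The preprint \cite{OAI} obtains convergence of uniformized Fortuin--Kasteleyn maps ($\gamma\in(\sqrt2,2)$). These combinatorial results all have $\gamma\ge\sqrt2$. The model studied here covers the whole complementary range $\gamma\in(0,\sqrt2)$.

The closest earlier work is \cite{Hol}. It is observed there that its methods should extend to other maps encoded by walks with i.i.d.\ steps, while further models require new ideas. The steps of the walk which encodes an active spanning tree are not independent. The law of a step depends on the type of the freshest remaining burger, which may have been produced arbitrarily long ago. Our general result, Theorem~\ref{thm-general}, allows any dependence with finite mean coding length, and uses no exact formula for the model.

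We follow \cite{GMS-tutte,Hol} in drawing the map by means of the SLE curve and proving an invariance principle in this embedding. We also share two ideas with \cite{Hol}: a strong coupling whose errors are local, and a comparison between the $0$- and $\gamma$-quantum cones. Comparing discrete maps to mated-CRT maps through a strong coupling goes back to \cite{GHS-dist}. Two ingredients are different. The first is the coupling itself (Proposition~\ref{prop-coupling}). Strong approximations for dependent sequences, such as \cite{BLW}, bound the maximal error, whereas we need to bound the error at every scale conditionally on the Brownian path. The second is the passage from energy bounds to the invariance principle. In place of the ergodic theorem of \cite{GMS-rw}, we use compactness and a zero--one law (Proposition~\ref{prop-01}).

\subsection{Basic notation}

We write $D(x,r)$ for an open disk, $\DD=D(0,1)$, and $|S|$ for the area of $S\subset\CC$. We set $\osc_I f=\sup_{s,t\in I}|f(s)-f(t)|$. For a path $B$ and an interval $I=[s,t]$, we write $B^I$ for the path $(B_{s+u}-B_s)_{u\in[0,t-s]}$. The letters $C,c$ denote positive constants which may change from line to line. ``With high probability'' means with probability tending to one as $n\to\infty$. Curves are compared in the uniform distance minimized over increasing reparametrizations, and $d_{\rm P}$ denotes the associated Prokhorov distance between laws of curves.

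\subsection{Words, maps and active spanning trees}\label{sec-words}

Let $X'=(X'_i)_{i\in\Z}$ be a word in the letters $\hb,\ho,\cb,\co$ (hamburger, hamburger order, cheeseburger, cheeseburger order). Let $Z=(Z^1,Z^2)$ be the linearly interpolated walk with $Z_0=0$ whose step $Z_i-Z_{i-1}$ equals $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$ in these four cases. Each order is matched with the most recent unmatched burger of its type.

When both coordinates of $Z$ are unbounded below in both time directions, the word encodes a locally finite tree-decorated planar map $(M,T)$ \cite{Mul,She}, with the following underlying graph. The vertices are the classes of integers under the relation which identifies $i\le j$ when $Z^1_i=Z^1_j=\min_{[i,j]}Z^1$. We write $v(i)$ for the class of $i$ and $t_v$ for the smallest element of a class $v$. Each matched pair of steps $k<k'$ gives one edge. For hamburgers it is the edge of $T$ joining $v(k-1)$ to $v(k)$. For cheeseburgers it joins $v(k)$ to $v(k')$. We call $k-1,k,k'-1,k'$ the \emph{sides} of this edge, and $i\mapsto v(i)$ the \emph{Peano curve}. Random walk on $M$ moves along a uniformly chosen incident edge.

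\begin{defn}
Let $(X_i)_{i\in\Z}$ be i.i.d.\ in a finite alphabet, and suppose $X'_i=F(X_i,X_{i-1},\dots)$ for a measurable function $F$. The \emph{coding length} $r_i$ is the least $j\ge1$ such that the values $X_{i-j+1},\dots,X_i$ a.s.\ determine $X'_i$. We say that $X'$ has \emph{finite mean coding length} if $\E r_0<\infty$.
\end{defn}

Peanosphere convergence is the following condition.
\begin{itemize}
\item[(P)] The process $n^{-1/2}Z_{n\cdot}$ converges in law, locally uniformly, to a centered Brownian motion with non-degenerate covariance matrix $\Sigma$.
\end{itemize}
Under (P) we define $\gamma\in(0,2)$ and $\kappa=16/\gamma^2$ by requiring that the correlation be $-\cos(4\pi/\kappa)$.

We now recall the model of \cite{GKMW}, for parameters in the set
\[
\mcl P=\big([0,1]\times[1,\infty)\big)\cup\big(\{0\}\times(0,\infty)\big).
\]
For $(y,z)\in\mcl P$ put $p=(1-y)/(1+y)$ and $q=(z-1)/(z+1)$. Let the $X_i$ be i.i.d.\ with
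\[
\PP(\so)=\tfrac p2,\quad \PP(\ho)=\PP(\co)=\tfrac{1-p}4,\quad \PP(\db)=\tfrac{q\vee0}2,\quad \PP(\eb)=\tfrac{(-q)\vee 0}2,\quad \PP(\hb)=\PP(\cb)=\tfrac{1-|q|}4 .
\]
The word $X'$ is obtained by looking, at each time, at the freshest unconsumed burger. A letter $\db$ becomes a burger of the same type, $\eb$ becomes a burger of the other type, and $\so$ becomes an order of the other type. By \cite[Lem.~1.11]{GKMW}, $(M,T)$ is the local limit of finite tree-decorated maps weighted by $y^{\mathrm a(T)}z^{\mathrm d(T)}$. Here the activity $\mathrm a(T)$ counts the orders which take the freshest burger, and the bending energy $\mathrm d(T)$ counts the burgers of the same type as the freshest one.

By \cite[Thms.~1.14 and 1.15]{GKMW}, (P) holds for all $(y,z)\in\mcl P$, with $\kappa>8$ unless $(y,z)=(1,1)$, in which case $\kappa=8$. One has $\cos(4\pi/\kappa)=(1-y)/2$ when $z=1$, and $\cos(4\pi/\kappa)=z/(1+z)$ when $y=0$. In particular every $\kappa>8$ occurs.

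\subsection{SLE-decorated Liouville quantum gravity}

For $\beta\in\{0,\gamma\}$, let $\PP_\beta$ be the law of the following pair. The field $h$ is the circle-average embedding of a $\beta$-quantum cone, with $\gamma$-LQG measure $\mu_h$. The curve $\eta$ is an independent whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$, parametrized by $\mu_h$-mass with $\eta(0)=0$. Unless stated otherwise, $\beta=\gamma$. We use the following known facts; see also the survey \cite{survey}.

\begin{itemize}
\item[(Q1)] The restriction $h|_\DD$ has the law of a whole-plane Gaussian free field (GFF) with mean zero on $\partial\DD$, minus $\beta\log|\cdot|$. Multiplying all masses by $b>0$ preserves the law of the curve-decorated surface. The unit disk of the new circle-average embedding is a disk $D(0,R_b)$, with $R_b\to\infty$ as $b\to0$ \cite[\S~4.3]{DMS}.

\item[(Q2)] Under $\PP_\gamma$, the left/right boundary length process $\mcl B=(\mcl B^1,\mcl B^2)$ is a Brownian motion with correlation $-\cos(4\pi/\kappa)$. It determines $(h,\eta)$ up to an independent uniform rotation. The curve-decorated surface is stationary under time shifts, and its past and future are independent \cite[Thms.~1.9 and 1.11]{DMS}, \cite{GHMS}. Consequently, for each interval $I$, the path $\mcl B^I$ and the curve-decorated surface $\eta(I)$, viewed modulo conformal maps, determine each other. We multiply the coordinates by constants so that $\mcl B$ has covariance $\Sigma$.

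\item[(Q3)] The curve $\eta$ is continuous and tends to $\infty$ at both ends. A fixed point is a.s.\ hit once, and each segment $\eta([s,t])$ with $s<t$ is the closure of its interior. For $s<t\le s'<t'$, the segments $\eta([s,t])$ and $\eta([s',t'])$ share a non-trivial connected set if and only if $\inf_{[s,t]}\mcl B^\sigma\vee\inf_{[s',t']}\mcl B^\sigma\le\inf_{[t,s']}\mcl B^\sigma$ for some $\sigma$. If $\kappa\ge8$, then $\eta([s,t])$ is a closed Jordan domain. Its left (resp.\ right) boundary is traced monotonically by the times $u$ at which $\mcl B^1$ (resp.\ $\mcl B^2$) attains its infimum over $[s,u]$ or over $[u,t]$ \cite[\S~8]{DMS}, \cite[\S~1.2]{GMS-harm}.

\item[(Q4)] For $\beta\in\{0,\gamma\}$ we have $\PP_\beta(\DD\not\subset\eta([-t,t]))\le Ct^{-c}$ \cite[Lem.~A.4]{GHS-exp}. With $\PP_0$-probability at least $1-C\ep^c$, every segment of mass at most $\ep$ which meets $D(0,1/2)$ has diameter at most $\ep^c$ \cite[\S~2]{GMS-harm}. If $\theta$ is independent and uniform in $[0,1]$ and $K=\eta([\theta-1,\theta])$, then $\diam(K)^2/|K|$ has finite moments of all orders under $\PP_0$ \cite[Thm.~4.1]{GMS-tutte}.

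\item[(Q5)] The law of the unparametrized curve $\eta$ is invariant under translations, rotations and dilations. The curve is a function of a whole-plane GFF, independent of $h$ and defined modulo a fixed additive period \cite{IG4}. Its segments in an open set are determined by this GFF in any neighborhood of the closure of the set \cite[\S~2]{GMS-harm}.
\end{itemize}

\subsection{Statement of main results}

We embed the part of $M$ traced by the Peano curve during $[-n,n]$, following \cite{GMS-tutte}. Call an integer $k\in[-n,n]$ a \emph{$\sigma$-boundary time} if $Z^\sigma_k$ is the minimum of $Z^\sigma$ over $[-n,k]$ or over $[k,n]$. List the $2$-boundary times in increasing order, followed by the $1$-boundary times in decreasing order. Let $v_1,\dots,v_s$ be the corresponding vertices in order of first appearance. Random walk cannot leave $V_n=\{v(k):|k|\le n\}$ before it hits one of these \emph{boundary vertices}.

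Let $\mathfrak p_j$ be the probability that the walk from $v(0)$ first hits the boundary in $\{v_1,\dots,v_j\}$. The \emph{Tutte embedding} $\Phi_n:V_n\to\overline\DD$ sends $v_j$ to $e^{2\pi i\mathfrak p_j}$ and is discrete harmonic at the other vertices. It depends only on the decorated map. For $\kappa\ge8$, its continuum counterpart is the conformal map $\Phi:\eta([-1,1])\to\overline\DD$ with $\Phi(0)=0$ and $\Phi(\eta(-1))=1$.

\begin{thm}\label{thm-active}
Let $(y,z)\in\mcl P$, and let $(M,T)$ be the infinite map decorated by an active spanning tree with bending energy. As $n\to\infty$, the following hold jointly in law.
\begin{enumerate}
\item The measure $\frac4n\sum_{v\in V_n}\delta_{\Phi_n(v)}$ converges weakly to the $\gamma$-LQG measure $\Phi_*(\mu_h|_{\eta([-1,1])})$.
\item The embedded Peano curve $t\mapsto\Phi_n(v(\lfloor nt\rfloor))$ converges uniformly on $[-1,1]$ to the space-filling $\SLE_\kappa$ curve $\Phi\circ\eta$.
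\item Given $(M,T)$, let $\mathbf P_v$ be the law of the image under $\Phi_n$ of the random walk started at $v$ and stopped at the boundary. Let $\mathbf W_x$ be the law of Brownian motion started at $x$ and stopped on $\partial\DD$. Then $\max_{v\in V_n}d_{\rm P}(\mathbf P_v,\mathbf W_{\Phi_n(v)})\to0$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm-active} is a consequence of the next two results.

\begin{thm}\label{thm-general}
Let $X'$ be any word with finite mean coding length which satisfies {\rm(P)}, with any $\gamma\in(0,2)$. For each $n$, couple $X'$ with $(h,\eta)$, in any way such that $n^{-1/2}Z_{n\cdot}-\mcl B\to0$ locally uniformly in probability. Place each vertex $v$ at $\psi_n(v)=\eta(t_v/n)$.
\begin{enumerate}
\item For each $R>0$, consider the conditional law, given $(X',h,\eta)$, of the embedded random walk started at $v$ and stopped on leaving $D(0,R)$. Its $d_{\rm P}$-distance from the law of Brownian motion started at $\psi_n(v)$ and stopped on leaving $D(0,R)$ tends to zero in probability, uniformly over $v$ with $|\psi_n(v)|<R$.
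\item If $\gamma\le\sqrt2$, then $\max_{|k|\le n}|\Phi_n(v(k))-\Phi(\eta(k/n))|\to0$ in probability. The three assertions of Theorem~\ref{thm-active} hold, with $4$ replaced by $1/\PP(X'_0=\hb)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-coding}
For each $(y,z)\in\mcl P$, the word of Section~\ref{sec-words} has finite mean coding length.
\end{thm}

The proof of Theorem~\ref{thm-coding} also confirms the prediction of \cite[Rem.~3.7]{GKMW} that only finitely many letters of the one-sided word $X_1X_2\cdots$ remain unidentified.

\begin{remark}
Every $\gamma\in(0,2)$ occurs in Theorem~\ref{thm-general}. For example, let the steps of $Z^1+Z^2$ be i.i.d.\ signs. Let the steps of $Z^1-Z^2$ be an independent symmetric Markov chain on $\{\pm1\}$ with holding probability $s\in(0,1)$. This word can be coded with geometric coding length, and the limiting correlation is $1-2s$.
\end{remark}

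\subsection{Outline}

Section~\ref{sec-coupling} couples $Z$ with a Brownian motion so that, at every scale, the error is a small power of the scale unless the Brownian path is atypical nearby. Section~\ref{sec-coding} uses this coupling to prove Theorem~\ref{thm-coding}.

In Section~\ref{sec-energy} we show that under this coupling the embedding $\psi_n$ has bounded energy per unit area. The locality of the errors is essential here, because a point chosen according to Euclidean area is visited by $\eta$ at an exceptional time for the Brownian motion.

In Section~\ref{sec-harmonic} we deduce that, along subsequences, discrete harmonic functions converge to solutions of an equation $\operatorname{div}(A\nabla u)=0$. The random matrix field $A$ is determined locally by the word, and a zero--one law forces it to be a constant multiple of the identity. Section~\ref{sec-conclusion} completes the proofs, and Section~\ref{sec-open} lists open problems.

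\section{Coupling with Brownian motion}\label{sec-coupling}

In this section we assume (P), together with a condition weaker than $\E r_0<\infty$:
\begin{equation}\label{eqn-weak}
\sum_{j=1}^n\PP(r_0>j)\le n^{o(1)} .
\end{equation}
Given powers of two $N$ and $m_0$, put $m_k=m_0N^k$. A \emph{block of level $k$} is a set $(jm_k,(j+1)m_k]\cap\Z$, which we also identify with the corresponding closed real interval. Its $N$ sub-blocks of level $k-1$ are its \emph{children}. For $l\ge k$, we write $I_l$ for the block of level $l$ which contains a given block $I$ of level $k$.

\begin{prop}\label{prop-coupling}
Fix $\alpha\in(0,1/2)$ and $A>0$. There exist $N,m_0,C$ with the following property. For each $\bar k$, there are a coupling of $X$ with a two-sided Brownian motion $B$ of covariance $\Sigma$, and measurable functions $F_0,\dots,F_{\bar k}$ with values in $[0,1]$, such that:
\begin{enumerate}
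\item the pairs $(X|_I,B^I)$, for blocks $I$ of level $\bar k$, are i.i.d.;
\item for each block $I$ of level $k\le\bar k$,
\[
\PP\big(\osc_I(Z-B)>m_k^\alpha\,\big|\,B\big)\le\sum_{l=k}^{\bar k}F_l(B^{I_l}),\qquad\text{where }\ \E F_l(B^{I_l})\le Cm_l^{-A}.
\]
\end{enumerate}
\end{prop}

After a linear change of coordinates, we assume in the rest of this section that $\Sigma=\Id$.

\subsection{Sums over blocks}

For an integer interval $I=(i,j]$, let $\mcl U(I)=\{k\in I:r_k>k-i\}$ be the set of letters which are not determined by $X|_I$. Let $S(I)$ be the sum of the steps of $Z$ indexed by $I\setminus\mcl U(I)$. It is a function of $X|_I$, and it differs from the increment of $Z$ over $I$ by at most $C\#\mcl U(I)$. Write $S_m=S((0,m])$.

\begin{lem}\label{lem-sums}
Fix $p\ge4$ and $a\in(0,1/2)$. For $m$ a power of two,
\[
\|\#\mcl U((0,m])\|_p\le Cm^a,\qquad |\E S_m|\le Cm^a,\qquad \big|m^{-1}\E[S_mS_m^T]-\Id\big|\le Cm^{a-1/2}.
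\]
Moreover, $m^{-1/2}S_m$ converges to a standard Gaussian in the $p$-Wasserstein distance.
\end{lem}

\begin{proof}
Let $0=i_0<i_1<\dots<i_j$. If $i_1,\dots,i_j\in\mcl U((0,m])$, then $r_{i_l}>i_l-i_{l-1}$ for each $l$. These $j$ events depend on disjoint sets of letters, so
\begin{equation}\label{eqn-binom}
\E\binom{\#\mcl U((0,m])}{j}\le\Big(\sum_{i=1}^m\PP(r_0>i)\Big)^j .
\end{equation}
With \eqref{eqn-weak}, this gives the first bound. The steps of $Z$ are centered, by (P) and the ergodic theorem, which gives the second.

If $I$ is divided into $N$ intervals $J_1,\dots,J_N$ of length $m$, then the $S(J_j)$ are i.i.d.\ and
\begin{equation}\label{eqn-additive}
\Big\|S(I)-\sum_jS(J_j)\Big\|_p\le CNm^a .
\end{equation}
Taking $N=2$ gives $\big|\|u\cdot S_{2m}\|_2-\sqrt2\|u\cdot S_m\|_2\big|\le Cm^a$ for each unit vector $u$. Hence $m^{-1}\E[S_mS_m^T]$ converges along powers of two, at rate $m^{a-1/2}$. Rosenthal's inequality then gives
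\[
\|S_{Nm}\|_p\le C\sqrt{Nm}+C_pN^{1/p}\|S_m\|_p+CNm^a .
\]
Fixing a large $N$ and iterating, we get $\|S_m\|_p\le C\sqrt m$, and this holds for every $p$. By (P), $m^{-1/2}S_m$ converges in law to a standard Gaussian. The moment bounds upgrade this to Wasserstein convergence and identify the limiting covariance.
\end{proof}

\subsection{Construction of the coupling, level by level}

If we couple each of $N$ consecutive blocks with a Gaussian vector, their errors add up. To cancel them, we insert the accumulated error as a drift in the last block. The resulting vector has a density close to one with respect to the Gaussian law. We then move it back to a Gaussian vector while changing its total sum very little. The tool for this is F\"ollmer's drift \cite{Fol}.

\begin{lem}\label{lem-transport}
Let $\nu$ be the standard Gaussian law on $\R^d$, and let $e:\R^d\to\R^2$ be an orthogonal projection. Let $\mcl D$ be a probability density with respect to $\nu$ such that $\|\mcl D\|_{4p}+\|1/\mcl D\|_{4p}\le L$, and put $\overline{\mcl D}=\E_\nu[\mcl D\,|\,e]$. There is a coupling of $Y\sim\mcl D\nu$ and $Y'\sim\nu$ such that
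\[
\|Y-Y'\|_p\le C\|\mcl D-1\|_{2p},\qquad \|e(Y)-e(Y')\|_p\le C\|\overline{\mcl D}-1\|_{2p},
\]
where $C$ depends only on $p$ and $L$.
\end{lem}

\begin{proof}
Realize $\nu$ as the law of the endpoint of a process $W$ which runs a Brownian motion in the range of $e$ during $[0,1]$, and a Brownian motion in the kernel of $e$ during $[1,2]$. Write $\mcl D_t=\E[\mcl D(W_2)\,|\,\mcl F_t]=1+\int_0^tu_s\cdot dW_s$, so that $\mcl D_1=\overline{\mcl D}$. Weight the underlying measure by $\mcl D_2$. Then $Y=W_2$ has law $\mcl D\nu$, and by Girsanov's theorem $Y'=W_2-\int_0^2u_s\mcl D_s^{-1}ds$ has law $\nu$. We have
\[
|e(Y)-e(Y')|\le\Big(\sup_t\mcl D_t^{-1}\Big)\Big(\int_0^1|u_s|^2ds\Big)^{1/2}.
\]
H\"older's inequality, Doob's inequality for $\mcl D_t^{-1}\le\E[\mcl D_2^{-1}\,|\,\mcl F_t]$, and the Burkholder--Davis--Gundy inequality give the second bound. The first is obtained in the same way on $[0,2]$.
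\end{proof}

We will attach to each block $I$ a standard Gaussian vector $\Gamma^I\in(\R^2)^I$. Let $\omega_I$ consist of $X|_I$ and the vectors $\Gamma^J$ for blocks $J\subset I$. For $I$ of level $k$, set
\[
G^I=m_k^{-1/2}\sum_{i\in I}\Gamma^I_i,\qquad \Delta^I=m_k^{-1/2}S(I)-G^I .
\]
Let $\zeta^I$ be $\Gamma^I$ minus the concatenation of the vectors of the children of $I$, with $\zeta^I=0$ at level $0$.

\begin{lem}\label{lem-levels}
Fix $a\in(0,1/2)$ and $p>2/a$. For a suitable $N$ and all large $m_0$, one can construct the vectors $\Gamma^I$ so that the $\omega_I$ are i.i.d.\ over the blocks of each level, and
\[
\|\Delta^I\|_p+\|\zeta^I\|_p\le Cm_k^{a-1/2}\qquad\text{for $I$ of level $k$.}
\]
\end{lem}

\begin{proof}
We describe one step of the construction, which is carried out independently in each block. Let $I$ have children of length $m$, with data indexed by $j=1,\dots,N$. Suppose $\|\Delta_j\|_p\le\rho$. Put $\ep=m^{a-1/2}$ and $\lambda=N^{2/p}\rho$, and assume $N\lambda\le1$. Below, $C_p$ depends only on $p$, and $C_N$ may also depend on $N$, $a$ and the law of the word.

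Write $\Delta_j=\Delta_j^\flat+\Delta_j^\sharp$, where $\Delta_j^\flat=\Delta_j\one_{|\Delta_j|\le\lambda}$. Since $\PP(|\Delta_j|>\lambda)\le N^{-2}$ and $p\ge4$, the inequalities of H\"older and Rosenthal give
\begin{equation}\label{eqn-sharp}
\E\big[(1+|G_j|)|\Delta_j^\sharp|\big]\le C_p\rho/N,\qquad \Big\|\sum_j|\Delta_j^\sharp|\Big\|_p\le C_pN^{1/p}\rho .
\end{equation}
Let $U=\sum_{j<N}\Delta_j^\flat$. Let $Y$ be the concatenation of $\Gamma_1,\dots,\Gamma_N$, with $m^{-1/2}U$ added to each entry of $\Gamma_N$. The density of $Y$ with respect to the standard Gaussian law is
\[
\mcl D=\E\big[\exp(U\cdot G_N-|U|^2/2)\,\big|\,\Gamma_1,\dots,\Gamma_N\big].
\]
As $|U|\le N\lambda\le1$, we have $\|\mcl D\|_{4p}+\|1/\mcl D\|_{4p}\le C_p$ and $\|\mcl D-1\|_{2p}\le C_N\rho$. We take $e=N^{-1/2}\sum_jG_j$, and claim that for $N$ large,
\begin{equation}\label{eqn-Dbar}
\|\overline{\mcl D}-1\|_{2p}\le C_p\lambda N^{-1/2}+C_N(\rho^2+\ep).
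\end{equation}

By Taylor's formula, $\overline{\mcl D}-1=\E[U\cdot G_N\,|\,e]+O(N^2\lambda^2)$ in $L^{2p}$. Let $f(G_1)=\E[\Delta_1^\flat\,|\,G_1]$. Given $\omega_1$ and $e$, the mean of $G_N$ is $(\sqrt Ne-G_1)/(N-1)$. Therefore
\[
\E[U\cdot G_N\,|\,e]=\E\big[f(G_1)\cdot(\sqrt Ne-G_1)\,\big|\,e\big].
\]
Given $e$, the vector $G_1$ is Gaussian with mean $N^{-1/2}e$ and covariance $(1-1/N)\Id$. Its density with respect to the standard Gaussian law, at a point $g$, is $1+N^{-1/2}e\cdot g+O(1/N)$. The error is measured in $L^{4p}$ of a standard Gaussian pair $(e,g)$. Since $|f|\le\lambda$, we obtain, with $\mathsf M=\E[f(G_1)G_1^T]$,
\[
\E[U\cdot G_N\,|\,e]=\sqrt N\,e\cdot\E f(G_1)+e^T\mathsf Me-\operatorname{tr}\mathsf M+O(\lambda N^{-1/2})\quad\text{in }L^{2p}.
\]
Only the symmetric part of $\mathsf M$ appears. By Lemma~\ref{lem-sums}, $|\E\Delta_1|\le C\ep$ and
\[
\E[\Delta_1G_1^T+G_1\Delta_1^T]=m^{-1}\E[S_mS_m^T]-\Id-\E[\Delta_1\Delta_1^T]=O(\ep+\rho^2).
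\]
Together with the first bound in \eqref{eqn-sharp}, this proves \eqref{eqn-Dbar}.

Let $\Gamma^I$ be the vector $Y'$ of Lemma~\ref{lem-transport}, sampled from its conditional law given $Y$. Then $\|\zeta^I\|_p\le C_N\rho$, and
\[
\Delta^I=\frac{S(I)-\sum_jS(J_j)}{\sqrt{Nm}}+\frac{\Delta_N+\sum_{j<N}\Delta_j^\sharp}{\sqrt N}+e(Y)-e(Y').
\]
By \eqref{eqn-additive}, \eqref{eqn-sharp} and \eqref{eqn-Dbar},
\[
\|\Delta^I\|_p\le C_pN^{2/p-1/2}\rho+C_N(\rho^2+\ep).
\]
Choose $N$ so that $C_pN^{2/p}\le N^a/2$. Then choose $\rho_0$ small, and finally $m_0$ so large that $m_0^{a-1/2}$ is much smaller than $\rho_0$ and, by Lemma~\ref{lem-sums}, level $0$ can be coupled with $\|\Delta\|_p\le\rho_0$. By induction, $\|\Delta^I\|_p\le\rho_0N^{k(a-1/2)}$ at level $k$.
\end{proof}

\subsection{Locality of the errors}

The corrections $\zeta^I$ are small, but they could carry information about where in $I$ the coupling has failed. We hide this information by adding noise which is larger than the corrections and still smaller than the permitted error.

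\begin{proof}[Proof of Proposition~\ref{prop-coupling}]
Apply Lemma~\ref{lem-levels} with $a=\alpha/10$, $ap\ge2A+3$ and $m_0$ large. It suffices to work in one block of level $\bar k$, whose Gaussian vector we denote by $\Gamma^*$. For any bounded set of levels $k$ we may take $F_k=1$.

\emph{Step 1: definition of $B$.} For a block $J$, let $P_J$ be the orthogonal projection onto the vectors which are supported in $J$, have sum zero, and are constant on each child of $J$. At level $0$ the last condition is omitted. We regard the top block also as a block of level $\bar k+1$, for which $P_J$ is the projection onto constant vectors. These projections have bounded rank and sum to the identity.

Put $\tau_l=m_l^{4a-1/2}$. Let $\bt$ be the operator which acts as $\tau_l$ on the range of $P_J$ for $J$ of level $l$, and let $\ba=(1-\bt^2)^{1/2}$. With $\xi$ an independent standard Gaussian vector, set
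\begin{equation}\label{eqn-noise}
\Gamma=\ba\Gamma^*+\bt\xi,\qquad \xi'=\bt\Gamma^*-\ba\xi .
\end{equation}
Then $\Gamma$ and $\xi'$ are independent standard Gaussian vectors, $\Gamma^*=\ba\Gamma+\bt\xi'$, and $\xi=\bt\Gamma-\ba\xi'$. Let $B$ have unit increments $\Gamma$, with independent Brownian bridges between integer times.

\emph{Step 2: good blocks.} Call a block $I$ of level $k$ \emph{good} if, for every block $J\subset I$, of level $l$ say, the numbers $\#\mcl U(J)$, $m_l^{1/2}|\Delta^J|$ and $m_l^{1/2}|\zeta^J|$ are at most $m_k^{2a}$, and also $|\Gamma^J|\le m_k^{2a}$ when $l=0$. This event depends only on $\omega_I$. By Markov's inequality, it fails with probability at most $Cm_k^{1-ap}$.

Suppose that $I_l$ is good for every $l\ge k$. For $J\subset I$ of level $l$, the vector $\Gamma^*|_J-\Gamma^J$ is the restriction of $\sum_{l'>l}\zeta^{J_{l'}}$. So the sum of $\Gamma^*$ over $J$ is within $Cm_k^{2a}$ of the increment of $Z$ over $J$. An initial segment of $I$ is a union of at most $Nk+1$ blocks and fewer than $m_0$ further points. Hence the partial sums of $\Gamma^*$ on $I$ are within $Cm_k^{3a}$ of those of $Z$.

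Suppose also that the Brownian bridges in $I$ are bounded by $m_k^a$, and that $|P_J\Gamma|,|P_J\xi'|\le m_{k\vee l}^a$ for every block $J$ of any level $l$ which contains $I$ or is contained in $I$. The partial sums on $I$ of $\Gamma^*-\Gamma=(\ba-1)\Gamma+\bt\xi'$ are then at most $\sum_l2\tau_lm_{k\wedge l}^{1/2}m_{k\vee l}^a\le Cm_k^{5a}$. Thus $\osc_I(Z-B)\le m_k^\alpha$ for large $k$.

Each condition in the last paragraph concerns either $\xi'$, which is independent of $B$, or one of the paths $B^{I_l}$. In both cases it fails with superpolynomially small probability at the corresponding scale. These conditions therefore contribute terms of the required form. It remains to bound $\PP(\text{some $I_l$ is not good}\,|\,\Gamma)$ on the event
\[
\mcl R=\big\{|P_{I_l}\Gamma|\le m_l^a\text{ for all }l>k\big\}.
\]

\emph{Step 3: removing the corrections one at a time.} For $k\le l\le\bar k$, let $\PP_l$ be the law obtained by using
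\[
\Gamma^{(l)}=\Gamma^*-\sum_{l'>l}\zeta^{I_{l'}}
\]
in place of $\Gamma^*$ in \eqref{eqn-noise}. Then $\PP_{\bar k}=\PP$. The vector $\Gamma^{(l)}$ is the concatenation of $\Gamma^{I_l}$ and of vectors $\Gamma^J$ for blocks $J$ which tile the complement of $I_l$. So it is a standard Gaussian vector, and its restriction to the complement of $I_l$ is independent of $\omega_{I_l}$. In particular $\Gamma$ has the same law under each $\PP_l$.

Let $\omega$ be the data of the whole top block. By the Gaussian shift formula, the laws of $(\omega,\Gamma)$ satisfy
\[
\log\frac{d\PP_l}{d\PP_{l-1}}=\langle\xi,w\rangle+\tfrac12|w|^2,\qquad w=\ba\bt^{-1}\zeta^{I_l},
\]
where $\xi$ is the noise under $\PP_l$. Let $E_l$ be the event that $I_l$ is not good, or that $l>k$ and this logarithm exceeds $C_1m_l^{-a}$. The constant $C_1$ is chosen below. Since $\sum_lm_l^{-a}<\infty$, induction on $l$ gives
\begin{equation}\label{eqn-hybrid}
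\PP\big(\text{some $I_l$, $l\ge k$, is not good}\,\big|\,\Gamma\big)\le C\sum_{l=k}^{\bar k}\PP_l(E_l\,|\,\Gamma).
\end{equation}

\emph{Step 4: each term is local.} Work under $\PP_l$. Let $Q_0$ and $Q_1$ be the projections onto the vectors supported in $I_l$ which have sum zero and which are constant, respectively. The operators $\ba$ and $\bt$ commute with $Q_0$. A unit vector $u$ in the range of $Q_1$ satisfies
\begin{equation}\label{eqn-haar}
u=\sum_{l'>l}P_{I_{l'}}u,\qquad |P_{I_{l'}}u|^2\le m_l/m_{l'-1},\qquad |P_{I_{l+1}}u|^2\ge1/2 .
\end{equation}
It follows that $|\bt^{-1}u|\le C\tau_l^{-1}$. If $I_l$ is good, then $|\zeta^{I_l}|\le m_l^{2a-1/2}$ and hence $|w|\le Cm_l^{-2a}$. Write
\[
\langle\xi,w\rangle=\langle Q_0\xi,\ba\bt^{-1}Q_0\zeta^{I_l}\rangle+\langle Q_1\ba\bt^{-1}\xi,Q_1\zeta^{I_l}\rangle .
\]
Given $\Gamma$, the vector $Q_1\ba\bt^{-1}\xi=Q_1\ba\Gamma-Q_1\ba^2\bt^{-1}\xi'$ is Gaussian. On $\mcl R$, by \eqref{eqn-haar}, its mean is $O(m_l^a)$ and its standard deviation is $O(\tau_l^{-1})$. So, outside an event of superpolynomially small conditional probability, the second term is at most $Cm_l^{-a}$ whenever $I_l$ is good.

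Let $E'$ be the event that $I_l$ is not good, or that the first term exceeds $m_l^{-a}$. For large $C_1$, it now suffices to bound $\PP_l(E'\,|\,\Gamma)$. As $\xi$ is independent of $\omega$, we have $\PP_l(E')\le Cm_l^{1-ap}$. The event $E'$ depends only on $\omega_{I_l}$ and $Q_0\xi$. Put $\widetilde G=Q_1\Gamma^{(l)}$, viewed as an element of $\R^2$. Given $(\Gamma,\xi')$, the conditional probability of $E'$ is then a function of $Q_0\Gamma$, $Q_0\xi'$ and $\widetilde G$. Averaging over $Q_0\xi'$ gives
\[
\PP_l(E'\,|\,\Gamma,\widetilde G)=\Psi(Q_0\Gamma,\widetilde G)
\]
for a function $\Psi$ with values in $[0,1]$.

Given $\Gamma$, the vector $\widetilde G=Q_1\ba\Gamma+Q_1\bt\xi'$ is an isotropic Gaussian with variance between $\tau_{l+1}^2/2$ and $\tau_{l+1}^2$. Its density is therefore at most $Cm_l$. On $\mcl R$, its mean is within $\sum_{l'>l}\tau_{l'}^2m_{l'}^a\le1/2$ of $Q_1\Gamma$. Hence, on $\mcl R$,
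\[
\PP_l(E'\,|\,\Gamma)\le Cm_l\int_{|g-Q_1\Gamma|\le1}\Psi(Q_0\Gamma,g)\,dg+Cm_l^{-A}.
\]
The right side is a function of $\Gamma|_{I_l}$. The Gaussian measure of the unit disk around $g$ is at most $Ce^{|g|}$ times the Gaussian density at $g$. So the mean of the first term is at most
\[
Cm_l\,\E_l\big[\one_{E'}e^{|\widetilde G|}\big]\le Cm_l\,\PP_l(E')^{1/2}\le Cm_l^{-A}.
\]
We insert this in \eqref{eqn-hybrid}, collect the terms at each level, and truncate the resulting functions at $1$.
\end{proof}

\section{Coding length for active spanning trees}\label{sec-coding}

In this section we prove Theorem~\ref{thm-coding}. The peanosphere limit first gives the weak bound \eqref{eqn-weak}. This makes the coupling available, and the coupling then gives a summable bound.

\begin{proof}[Proof of Theorem~\ref{thm-coding}]
If $(y,z)=(1,1)$, then $X'=X$. If $y=0$, then all orders are $\so$ and the freshest burger is never consumed. Every letter after an $\hb$ or a $\cb$ is then determined, so $r_0$ has a geometric tail. We may thus assume $y>0$, $z\ge1$ and $\kappa>8$.

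Read $X_1X_2\cdots$ starting from an empty stack. A letter $\db$ or $\so$ is \emph{unidentified} if it arrives when no burger of known type remains on the stack. Let $\mcl V$ be the set of times $i\ge0$ at which no burger of known type remains, and let $\mcl N_i$ be the number of unidentified letters up to time $i$. We use three facts from \cite{GKMW}. The set $\mcl V$ is a renewal set (proof of Lemma~3.4 there). The sequence $u_i=\PP(i\in\mcl V)$ is non-increasing, as it is the tail of the time $J$ of \S~3.3 there. Finally, $\E\mcl N_n=o(n^{1/2})$ (Lemma~3.19 there).

If $i\notin\mcl V$, then $X_1,\dots,X_{i+1}$ determine $X'_{i+1}$, so $\PP(r_0>i+1)\le u_i$. If $i\in\mcl V$, then each burger of $X'_1\cdots X'_i$ which is unconsumed at time $i$ comes from an unidentified $\db$. Therefore
\begin{equation}\label{eqn-cone}
Z^\sigma_i-\min_{[0,i]}Z^\sigma\le\mcl N_i\qquad\text{for }\sigma=1,2\text{ and }i\in\mcl V .
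\end{equation}

A Brownian motion with negative correlation a.s.\ has no positive time at which both coordinates attain a running infimum \cite{Eva,Shi}. By (P) and \eqref{eqn-cone}, it follows that $\PP(\mcl V\cap(n,2n]\ne\emptyset)\to0$. Let $U(n)=\sum_{i=0}^nu_i$. The renewal property gives
\[
U(2n)-U(n)\le\PP(\mcl V\cap(n,2n]\neq\emptyset)\,U(n).
\]
Hence $U(n)=n^{o(1)}$, and \eqref{eqn-weak} holds. As in \eqref{eqn-binom}, all moments of $\mcl N_n\le\#(\mcl V\cap[0,n])$ are at most $n^{o(1)}$.

Apply Proposition~\ref{prop-coupling} with $A=2$, and let $m=m_{\bar k}$. By \eqref{eqn-cone},
\[
u_m\le Cm^{-2}+\PP\Big(B^\sigma_m-\inf_{[0,m]}B^\sigma\le2m^\alpha\text{ for }\sigma=1,2\Big).
\]
Reverse time and apply a linear map. The last event then says that a standard planar Brownian motion, started within $Cm^\alpha$ of the apex of a wedge of angle $4\pi/\kappa$, stays in the wedge for time $m$. This has probability at most $Cm^{-(1-2\alpha)\kappa/8}$ \cite{Spi}. For small $\alpha$ the exponent exceeds $1$. Since $u_i$ is monotone and the $m_{\bar k}$ grow geometrically, $\sum_iu_i<\infty$. Thus $\E r_0<\infty$. Moreover $\mcl V$ is transient, so $\#\mcl V$ is geometric and $\mcl N_\infty<\infty$ a.s.
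\end{proof}

\section{Energy of the SLE/LQG embedding}\label{sec-energy}

From now on we assume (P) and $\E r_0<\infty$. Fix a small $\alpha$ and a large $A$, to be chosen in terms of $\gamma$. Until Section~\ref{sec-conclusion}, $n$ is a power of two, and $m=m_{\bar k}$ is the largest $m_k$ which is at most $n^{1-\alpha}$. We put $B_t=n^{1/2}\mcl B_{t/n}$. Given $(h,\eta)$, we sample $X$ from its conditional law given $B$ in Proposition~\ref{prop-coupling}. We write $\psi=\psi_n$.

\subsection{Chords}

Define the \emph{cells} $K_k=\eta([\frac{k-1}n,\frac kn])$ and the minima $b^\sigma_k=\inf_{[k-1,k]}B^\sigma$. A \emph{chord} is a triple $\chi=(i,j,\sigma)$, with integers $i<j$ in the window $\mcl W=[-n\log n,n\log n]$, such that
\begin{equation}\label{eqn-chord}
Z^\sigma_i=Z^\sigma_j=\min_{[i,j]}Z^\sigma\qquad\text{or}\qquad b^\sigma_i\vee b^\sigma_j\le\min_{i<k<j}b^\sigma_k .
\end{equation}
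If the second condition holds for some $\sigma$, we say that $i$ and $j$ are \emph{adjacent}. This is the mated-CRT graph, and by (Q3) it is the graph of cells which share a non-trivial connected set. For fixed $t$, with high probability every triple satisfying \eqref{eqn-chord} with one end in $[-tn,tn]$ has both ends in $\mcl W$. We only work in bounded subsets of $\CC$, and we assume this without further mention.

To a chord $\chi=(i,j,\sigma)$ we attach three nested sets of integers in $[i,j]$:
\[
\Lambda^0_\chi=\{k:b^\sigma_k\le b^\sigma_i\vee b^\sigma_j\},\qquad
\Lambda^1_\chi=\Big\{k:Z^\sigma_k\le\max_{\Lambda^0_\chi}Z^\sigma\Big\},\qquad
\Lambda_\chi=\Big\{k:b^\sigma_k\le\max_{\Lambda^1_\chi}b^\sigma\Big\}.
\]
They all contain $i$ and $j$. Consecutive elements of $\Lambda^0_\chi$, or of $\Lambda_\chi$, are adjacent. Consecutive elements $k<k'$ of $\Lambda^1_\chi$ either differ by one or satisfy $Z^\sigma_k=Z^\sigma_{k'}<\min_{(k,k')\cap\Z}Z^\sigma$. In both cases, either $v(k)=v(k')$, or these two vertices are joined by an edge of $M$ which has $k$ as a side.

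Put $\delta_\chi=1+\osc_{[i-1,j]}(Z-B)$. The oscillation of $Z^\sigma_k-b^\sigma_k$ over $[i,j]$ is at most $2\delta_\chi$. Under either condition in \eqref{eqn-chord}, $b^\sigma_i\vee b^\sigma_j\le\min_{[i,j]}b^\sigma+2\delta_\chi$. It follows that
\begin{equation}\label{eqn-bottom}
b^\sigma_k\le\min_{[i,j]}b^\sigma+6\delta_\chi\qquad\text{for all }k\in\Lambda_\chi .
\end{equation}

We now define lengths which control the geometry of the embedded map:
\[
d_\chi=\sum_{j\in\Lambda_\chi}\diam K_j,\qquad \ell_k=\max_{\chi:\,k\in\Lambda_\chi}d_\chi,\qquad \ell(e)=4\sum_{k\text{ a side of }e}\ell_k,\qquad \lambda_n=\sum_k\ell_k^2\,\delta_{\eta(k/n)} .
\]
Orient the edges of $M$ arbitrarily. Write $e^\pm$ for the endpoints of $e$, and $\nabla u(e)=u(e^+)-u(e^-)$.

\begin{lem}\label{lem-geometry}
For each edge $e$ we have $|\psi(e^+)-\psi(e^-)|\le\ell(e)$. For each circle or line segment $S$, there is a set $V(S)$ of vertices with the following properties.
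\begin{enumerate}
\item $V(S)$ contains $v(k)$ whenever $K_k$ meets $S$.
\item For each function $u$, we have $\osc_{V(S)}u\le\sum_e|\nabla u(e)|\,\one\{\dist(\psi(e^-),S)\le\ell(e)\}$.
\item If $S$ is a circle, and $\psi$ maps exactly one endpoint of $e$ into the open disk bounded by $S$, then $e$ has an endpoint in $V(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
The endpoints of an edge $e$ are $v(i)$ and $v(j)$, for two sides $i,j$ which form a chord. Also $(t_{v(k)},k,1)$ is a chord unless $t_{v(k)}=k$. So $\psi(e^+)$ and $\psi(e^-)$ are joined by the cells indexed by the sets $\Lambda^0_\chi$ of at most three chords. Each of these chords has an end $k$ for which $v(k)$ is an endpoint of $e$. This gives the first assertion. It also shows that if $k$ is a side of $e$ and $k\in\Lambda_\chi$, then all cells indexed by $\Lambda_\chi$ lie within $\ell(e)$ of $\psi(e^-)$.

Let $\mcl J$ be the set of $k$ such that $K_k$ meets $S$. We claim that $\mcl J$ is connected in the mated-CRT graph. Otherwise it splits into two classes with no adjacency between them. The unions $H_1,H_2$ of their cells cover $S$, so they meet at a point of $S$, and they cover a small disk around that point. The set $H_1\cap H_2$ separates this disk, because cells are closures of their interiors. But $H_1\cap H_2$ is a finite union of totally disconnected compact sets, and such a set cannot separate a disk.

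Let $V(S)$ be the union of the sets $v(\Lambda^1_\chi)$ over the chords $\chi$ for which $\Lambda^0_\chi$ meets $\mcl J$. Property 1 holds since $(k,k+1,1)$ is a chord, and property 3 follows from the first paragraph. Each of these sets $v(\Lambda^1_\chi)$ is connected by edges $e$ with $\dist(\psi(e^-),S)\le\ell(e)$, and it meets $v(\mcl J)$. Adjacent elements of $\mcl J$ lie in a common set $\Lambda^1_\chi$. Hence $V(S)$ is connected by such edges, which gives property 2.
\end{proof}

The main result of this section is the following.

\begin{prop}\label{prop-energy}
For each compact set $\mcl K\subset\CC$, we have $\max\{\ell_k:\eta(k/n)\in\mcl K\}\to0$ in probability. The measures $\lambda_n$ are tight for the vague topology, and every subsequential limit in law is a.s.\ absolutely continuous with respect to Lebesgue measure.
\end{prop}

\subsection{Estimates at a fixed point of the plane}

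The next lemma transfers Brownian estimates to the cell which contains a fixed point. In it, cells are defined using the time grid $\ep(\theta+\Z)$, where $\theta$ is independent and uniform in $[0,1]$. Let $j$ be the index of the cell containing $x$.

\begin{lem}\label{lem-typical}
There is $c=c(\gamma)>0$ with the following property. Let $\mcl K\subset\DD\setminus\{0\}$ be compact, let $L>0$, and let $s>0$ be such that $D(x,4s)\subset\DD\setminus\{0\}$ for all $x\in\mcl K$. Let $\Omega_x(T)$ be the event that the cells with $|i-j|\le T$ lie in $D(x,s)$ and that the circle average $h_{2s}(x)$ lies in $[-L,L]$. The following hold uniformly over $x\in\mcl K$ and $\ep>0$.
\begin{enumerate}
\item Let $\widehat B$ be the path of increments of $\mcl B$ over the cells $j-1,j,j+1$, rescaled to duration $3$ by Brownian scaling. For each measurable $F$ with values in $[0,1]$,
\[
\E\big[F(\widehat B)\one_{\Omega_x(1)}\big]\le C\big(\E F(\mcl B^{[0,3]})\big)^c .
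\]
\item The probability that $\Omega_x(T)$ occurs and that $j$ is within mated-CRT distance $T^c$ of $\{i:|i-j|\ge T\}$ is at most $CT^{-c}$.
\item For every $p$, the $p$th moment of $\one_{\Omega_x(1)}\diam(K_j)^2/|K_j|$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Change coordinates by $y\mapsto x+2sy$. By (Q1), the field on $\DD$ becomes the $0$-quantum cone field, plus an independent Gaussian constant which is determined by $h_{2s}(x)$, plus a deterministic smooth function. On $D(0,1/2)$, for bounded values of the constant, this is a bounded Cameron--Martin shift. By (Q5), the law of the unparametrized curve is unchanged. Let $H$ be a $[0,1]$-valued function of this curve, of $\theta$, and of the field in $D(0,1/2)$, and let $H_x$ be its value in the coordinates around $x$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn-compare}
\E_\gamma\big[H_x\one_{|h_{2s}(x)|\le L}\big]\le C(\E_0H)^{1/2},\qquad \E_0H\le C(\E_\gamma H_x)^{1/2}.
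\end{equation}
On $\Omega_x$, the quantities in the lemma are functions of this kind. So it is enough to prove the three bounds under $\PP_0$, for $x=0$ and without the indicators. By (Q1), the laws of these quantities under $\PP_0$ do not depend on $\ep$. Assertion 3 is then part of (Q4).

For assertion 2, take $\ep=T^{-1/2}$. By (Q4), with probability at least $1-CT^{-c}$ no cell with $|i-j|\ge T$ meets $\DD$, and all cells which meet $D(0,1/2)$ have diameter at most $T^{-c}$. A chain of cells from $j$ to such an $i$ then has at least $T^c/2$ elements.

For assertion 1, let $f=\E F(\mcl B^{[0,3]})$. The three cells lie in $D(0,1/2)$ with $\PP_0$-probability at least $1-C\ep^c$. We apply the second bound in \eqref{eqn-compare} at the point $x=1/2$, with $s=1/10$. Under $\PP_\gamma$ this point is hit during $[-t,t]$ with probability at least $1-Ct^{-c}$. On each of the $O(t/\ep)$ triples of cells in this time interval, $\mcl B$ is a Brownian motion. Hence
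\[
\E_0F(\widehat B)\le C\ep^c+C\big(ft/\ep+t^{-c}\big)^{1/2}.
\]
Take $\ep=f^{1/4}$ and $t=f^{-1/4}$, and decrease $c$.
\end{proof}

\subsection{Proof of the energy bound}

Define weights and a density by
\[
w_j=\sum_{\chi:\,j\in\Lambda_\chi}(\#\Lambda_\chi)^2,\qquad g_n(x)=w_j\,\frac{\diam(K_j)^2}{|K_j|}\quad\text{for }x\in K_j .
\]

\begin{lem}\label{lem-g}
For each compact $\mcl K\subset\CC$, the random variables $\int_{\mcl K}g_n^2$ are tight.
\end{lem}

\begin{proof}
We first make three reductions. The argument below is unchanged if $\mcl W$ is doubled, or if all masses are multiplied by a fixed constant. By (Q1), the case $\mcl K\subset\DD\setminus\{0\}$ therefore gives all compact subsets of $\CC\setminus\{0\}$. Shifting time by $n$ preserves the coupling and moves the origin to $\eta(1)$, which gives all compact sets. Finally, shifting time by an independent uniform amount in $[0,m]$ changes the embedding by a tight affine map. So we may assume that $\mcl K\subset\DD\setminus\{0\}$, and that the cells and the blocks of all levels have a uniform phase which is independent of $(h,\eta)$.

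Say that a chord has \emph{scale $k$} if its length lies in $[m_{k-1},m_k)$, with $m_{-1}=0$. Put $T=m_k$. If $k\le\bar k$, let $I(j,k)$ be the union of the block of level $k$ containing $j$ and its two neighbors. If $k>\bar k$, let it be $\mcl W$, enlarged by one unit. Call $j$ \emph{regular at scale $k$} if:
\begin{enumerate}
\item[(i)] $1+\osc_{I(j,k)}(Z-B)\le4T^{3\alpha}$;
\item[(ii)] for each $\sigma$ and each integer interval $I'\subset I(j,k)$, at most $T^{7\alpha}$ indices $i\in I'$ satisfy $b^\sigma_i\le\min_{I'}b^\sigma+48T^{3\alpha}$.
\end{enumerate}

Condition (ii) depends only on $B^{I(j,k)}$. Suppose it fails, put $\delta=48T^{3\alpha}$, and let $i_0$ be the first of the indices in question. After time $i_0$, the path $B^\sigma$ visits $(-\infty,b^\sigma_{i_0}+\delta]$ at $cT^\alpha$ times separated by $\delta^2$, without going below $b^\sigma_{i_0}-\delta$. After each visit it goes below that level within time $\delta^2$ with probability at least $c$. For a fixed interval $I(j,k)$, condition (ii) thus fails with probability at most $Ce^{-cT^\alpha}$ times the length of the interval.

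The window $\mcl W$ meets $O(n^\alpha\log n)$ blocks of level $\bar k$. By Proposition~\ref{prop-coupling} and a union bound, with high probability all indices are regular at all scales $k>\bar k$. Let $\Omega_n$ be the event that this holds, that $\sup_{x\in\mcl K}|h_{2s}(x)|\le L$, and that every segment of mass at most $3n^{-\alpha}$ which meets $\mcl K$ has diameter less than $s$. By taking $L$ large, we can make $\liminf_n\PP(\Omega_n)$ as close to $1$ as we like.

The chords of scale $k$ always contribute at most $CT^4$ to $w_j$. Suppose that $j$ is regular at scale $k$, and let $\chi=(i,i',\sigma)$ be such a chord with $j\in\Lambda_\chi$. By \eqref{eqn-bottom}, $\#\Lambda_\chi\le T^{7\alpha}$. Let $i_0$ be the smallest left end among these chords, for the given $\sigma$. Applying \eqref{eqn-bottom} twice gives
\[
b^\sigma_i\le b^\sigma_j+24T^{3\alpha}\le\min_{[i_0,j]}b^\sigma+48T^{3\alpha}.
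\]
So there are at most $T^{7\alpha}$ possible left ends, and likewise at most $T^{7\alpha}$ right ends. The contribution to $w_j$ is therefore at most $2T^{28\alpha}$. Moreover, $\Lambda_\chi$ is connected in the mated-CRT graph. So for $k\ge1$ the contribution vanishes unless $j$ is within graph distance $T^{7\alpha}$ of an index at time distance at least $T/(2N)$.

Now let $j$ be the index of the cell containing a fixed $x\in\mcl K$. By Proposition~\ref{prop-coupling}, and assertion 1 of Lemma~\ref{lem-typical} applied to the blocks of each level $l\ge k$,
\[
\PP(\Omega_n,\ j\text{ is not regular at scale }k)\le C\sum_{l\ge k}m_l^{-cA}\le CT^{-cA}.
\]
We also apply assertion 2, with $\lfloor\sqrt T\rfloor$ in place of $T$. This is allowed on $\Omega_n$, since only scales with $T\le Cn\log n$ occur. If $\alpha<c/300$, it shows that the graph distance event above has probability at most $CT^{-c/2}$ on $\Omega_n$. Hence
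\[
\|w_j\one_{\Omega_n}\|_4\le C\sum_k\big(m_k^{4-cA/4}+m_k^{28\alpha-c/8}\big),
\]
which is finite once $A>16/c$. With assertion 3 and the Cauchy--Schwarz inequality, we get $\E[g_n(x)^2\one_{\Omega_n}]\le C$. Integrating over $\mcl K$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-energy}]
Let $\chi$ be a chord such that a cell indexed by $\Lambda_\chi$ meets $\mcl K$. Let $d$ be the sum of the diameters of those cells indexed by $\Lambda_\chi$ which meet the $1$-neighborhood of $\mcl K$. Let $\ep_n$ be the largest diameter of any cell which meets this neighborhood, so that $\ep_n\to0$ in probability. If $\ep_n<1$, then with $\mcl K'$ the $2$-neighborhood of $\mcl K$,
\[
d\le\ep_n\,\#\Lambda_\chi,\qquad d^2\le(\#\Lambda_\chi)^{-1}\int_{\mcl K'}g_n ,
\]
the second bound by the Cauchy--Schwarz inequality. Thus $d^3\le\ep_n\int_{\mcl K'}g_n$, which tends to zero in probability. When $d<1$, connectedness gives $d=d_\chi$. This proves the first assertion.

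Next, $\ell_k^2\le\sum_{\chi:\,k\in\Lambda_\chi}\#\Lambda_\chi\sum_{j\in\Lambda_\chi}\diam(K_j)^2$. Summing over $k$ shows that for $O\subset\mcl K$,
\[
\lambda_n(O)\le\int_{O'}g_n\le|O'|^{1/2}\|g_n\|_{L^2(\mcl K')},
\]
where $O'$ is a neighborhood of $O$ whose width tends to zero, uniformly in $O$. The remaining assertions follow from Lemma~\ref{lem-g}.
\end{proof}

\section{Convergence of discrete harmonic functions}\label{sec-harmonic}

\subsection{A zero--one law for locally determined fields}

We will meet two random fields on $\CC$ which arise as subsequential limits, and which on each segment $\eta(I)$ depend only on the data of the time interval $I$. Here we show that every such field is constant.

Let $\mcl I$ be the set of closed intervals with dyadic rational endpoints and length $2^{-i}$ for some $i\ge0$. The components of the interior of $\eta(I)$ are simply connected, and they cover almost all of $\eta(I)$. For each dyadic $t$ in the interior of $I$, let $f$ be the conformal map from $\DD$ onto the component containing $\eta(t)$, with $f(0)=\eta(t)$. We fix its rotation by requiring $f^{-1}(\eta(t'))>0$, where $t'$ is the first other dyadic time whose image lies in this component, in a fixed enumeration relative to $I$. We call these maps the \emph{charts} of $I$. By (Q2), $f^{-1}\circ\eta$ is a function of $\mcl B^I$. For a field $A$ of symmetric $2\times2$ matrices, we put $A^f(y)=O^TA(f(y))O$, where $O$ is the rotation by $\arg f'(y)$.

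\begin{prop}\label{prop-01}
Let $A$ be a random measurable field of symmetric matrices, and let $(Y_I)_{I\in\mcl I}$ be random variables, defined on the same space as $(h,\eta)$. Assume the following.
\begin{enumerate}
\item The law of $(\mcl B^I,Y_I)$ depends only on the length of $I$. For each tiling of $\R$ by intervals of $\mcl I$ of equal length, these pairs and the rotation in {\rm(Q2)} are independent.
\item The fields $A^f$, for $f$ a chart of $I$, are a.e.\ equal to a measurable function of $Y_I$, which depends only on the length of $I$.
\end{enumerate}
Then there is a deterministic number $a$ such that a.s.\ $A=a\Id$ almost everywhere.
\end{prop}

\begin{proof}
\emph{Step 1: $A$ is determined by $(h,\eta)$.} Given $(h,\eta)$, the restrictions of $A$ to the segments $\eta(I)$ of a tiling are independent. Let $H$ be a bounded function and $O$ a bounded set. The conditional variance of $\int_OH(A(x))\,dx$ is at most a constant times $|O|\max_I|O\cap\eta(I)|$. This tends to zero as the tiling is refined.

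\emph{Step 2: $A$ is determined locally, in a stationary way.} The conditional law of $Y_I$ given $(h,\eta)$ depends only on $\mcl B^I$. So by Step 1, the fields $A^f$ are a function of $\mcl B^I$, which depends only on the length $\ell$ of $I$. For real $s$, apply this function to $\mcl B^{[s,s+\ell]}$ to get a field $A_{s,\ell}$ on $\eta([s,s+\ell])$, extended by zero. For dyadic $s$ it agrees with $A$ on this segment.

The same holds a.s.\ for each real $s$, because $s\mapsto A_{s,\ell}$ is continuous in probability, for the topology of local convergence in measure. To see this, normalize the embedding by $\eta(0)=0$ and $\eta(1)=1$, so that it is a function of $\mcl B$. Then $A_{s,\ell}$ is obtained by evaluating $A_{0,\ell}$ on the path $\mcl B$ shifted by $s$, and applying the map $x\mapsto\eta(s)+(\eta(s+1)-\eta(s))x$. The first operation is continuous in probability by Lusin's theorem, and the second is continuous.

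\emph{Step 3: $A(x)$ is a function of a germ.} Let $t_x$ be the time at which $\eta$ hits $x$. Take the approximate limit at $x$ of $A_{t_x-u\ell,\ell}$, average it over $u\in[0,1]$, and let $\ell=2^{-i}\to0$. Call the result $\Xi(h,\eta,x)$, and set it to zero if it does not exist. By Step 2 and Fubini's theorem, for a.e.\ $x$ we a.s.\ have $A(x)=\Xi(h,\eta,x)$. The functional $\Xi$ commutes with translations and rotations. For every $r>0$, it depends only on $h|_{D(x,r)}$ and on the unparametrized segment of $\eta$ in $D(x,r)$ which passes through $x$.

Consider $\Xi(h,\eta,0)$ under $\PP_0$. By (Q1) and (Q5), it is measurable with respect to the germ $\sigma$-algebra at $0$ of two independent GFFs. This $\sigma$-algebra is trivial. Indeed, near $0$ the fields are absolutely continuous with respect to zero-boundary GFFs on $\DD$, and the Gaussian Hilbert spaces of their restrictions to $D(0,r)$ decrease to $\{0\}$, since points have zero capacity. So $\Xi(h,\eta,0)$ is $\PP_0$-a.s.\ equal to a deterministic matrix. By rotation invariance this matrix is $a\Id$ for some $a$.

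For $x\notin\{0\}\cup\partial\DD$, the law of the $\gamma$-quantum cone field near $x$ is absolutely continuous with respect to the translated law of the $0$-quantum cone field near $0$. Hence $\Xi(h,\eta,x)=a\Id$ a.s.\ under $\PP_\gamma$.
\end{proof}

Our first application shows that the limiting energy density is bounded.

\begin{lem}\label{lem-constant}
Every subsequence has a further subsequence along which $\lambda_n$ converges in probability to a deterministic multiple of Lebesgue measure.
\end{lem}

\begin{proof}
For $I\in\mcl I$ and $n$ large, $nI$ is a union of blocks of level $\bar k$. Let $J$ be the part of $nI$ which follows the last element of $\mcl U(nI)$. Since $\E r_0<\infty$, the length of $nI\setminus J$ is tight.

For a chart $f$ of $I$, define $\ell^f_k$ in the same way as $\ell_k$, with two changes. We use only chords inside $J$ for which the cells indexed by $\Lambda_\chi$ lie in $f(\DD)$, and we measure diameters after applying $f^{-1}$. Let $Y^n_I$ be the family of sums
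\[
\sum_k\varphi\big(f^{-1}(\eta(k/n))\big)\,(\ell^f_k)^2,
\]
indexed by the charts $f$ of $I$ and by a countable dense family of nonnegative $\varphi\in C_c(\DD)$. It is a function of $\mcl B^I$ and $X|_{nI}$.

Pass to a subsequence along which $(h,\eta)$, the charts, $\lambda_n$ and all the $Y^n_I$ converge jointly in law. By Proposition~\ref{prop-energy}, the limit of $\lambda_n$ has a density $g$. The limits $Y_I$ satisfy the first hypothesis of Proposition~\ref{prop-01}, by assertion 1 of Proposition~\ref{prop-coupling}.

Since $\ell_k\to0$ locally uniformly, with high probability no relevant chord is omitted for the indices $k$ in the above sum. For these indices, $\ell^f_k=(1+o(1))|(f^{-1})'(\eta(k/n))|\,\ell_k$. So the limit of the sum is $\int\varphi(y)g(f(y))\,dy$. Thus the second hypothesis holds for $A=g\Id$, and $g$ is a deterministic constant.
\end{proof}

\subsection{Subsequential limits of Dirichlet problems}

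This subsection is deterministic. It adapts the $H$-convergence method of Murat and Tartar \cite{MT} to our graphs. We consider a sequence of realizations such that Lemma~\ref{lem-geometry} holds in each bounded set for large $n$, the lengths $\ell_k$ tend to zero locally uniformly, and
\begin{equation}\label{eqn-bounded}
\limsup_n\sum_{e:\,\psi(e^-)\in\mcl K}\ell(e)^2\le C|\mcl K|\qquad\text{for all compact }\mcl K .
\end{equation}
Each integer occurs twice as a side of an edge, so \eqref{eqn-bounded} holds whenever $\lambda_n$ converges to a multiple of Lebesgue measure.

We call $(U_n,\varphi_n)$ \emph{admissible data} if $U_n=f_n(\DD)$, where the $f_n$ converge uniformly on a neighborhood of $\overline\DD$ to a univalent map $f$, and if $\varphi_n\to\varphi$ in $C^1_{\rm loc}(\CC)$. Put $U=f(\DD)$. The associated \emph{discrete solution} $u_n$ is harmonic at the vertices with $\psi(v)\in U_n$, and equals $\varphi_n\circ\psi$ at all other vertices. Its \emph{energy} is the sum of $\nabla u_n(e)^2$ over the edges with an endpoint in $\psi^{-1}(U_n)$. We say that $u_n\to u$ if $u_n(v)-u(\psi(v))\to0$ locally uniformly.

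\begin{prop}\label{prop-H}
There are a subsequence and a measurable field $A$ of symmetric matrices, with $C^{-1}\Id\le A\le C\Id$, such that the following holds for all admissible data. The discrete solutions converge to the continuous function $u$ which equals $\varphi$ outside $U$ and minimizes $\int_U\nabla u\cdot A\nabla u$ over $\varphi+H^1_0(U)$. Their energies converge to this minimum.
\end{prop}

\begin{proof}
\emph{Step 1: equicontinuity.} The functions $u_n$ are locally bounded, by the maximum principle. Their energies are bounded, by comparison with $\varphi_n\circ\psi$ and \eqref{eqn-bounded}. We use the Courant--Lebesgue argument. Let $S_r=\partial D(x,r)$. Property 2 of Lemma~\ref{lem-geometry}, the Cauchy--Schwarz inequality and \eqref{eqn-bounded} give
\[
\limsup_n\int_\delta^{\sqrt\delta}\osc_{V(S_r)}u_n\,\frac{dr}r\le C\Big(\int_{D(x,2\sqrt\delta)\setminus D(x,\delta/2)}\frac{dy}{|y-x|^2}\Big)^{1/2}\le C\sqrt{\log(1/\delta)} .
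\]
So for large $n$ there is $r\in[\delta,\sqrt\delta]$ with $\osc_{V(S_r)}u_n\le C/\sqrt{\log(1/\delta)}$.

If $D(x,2\sqrt\delta)\subset U$, then property 3 and the maximum principle give the same bound for the oscillation of $u_n$ in $D(x,\delta)$. Suppose instead that $x\in\partial U$ and $\delta$ is small. By property 1, $V(S_r)$ contains a vertex mapped outside $U_n$, at which $u_n$ is within $C\sqrt\delta+o(1)$ of $\varphi(x)$. The maximum principle then shows that $u_n$ is within $C/\sqrt{\log(1/\delta)}$ of $\varphi(x)$ in $D(x,\delta)$. Hence every subsequence of $u_n$ has a further subsequence which converges to a continuous function $u$, equal to $\varphi$ outside $U$.

\emph{Step 2: gradients and fluxes.} Let $u_n\to u$ be any convergent sequence with locally bounded energy. Along a subsequence, the measures
\[
\sum_e\nabla u_n(e)^2\,\delta_{\psi(e^-)},\qquad \sum_e\nabla u_n(e)\,\big(\psi(e^+)-\psi(e^-)\big)\,\delta_{\psi(e^-)}
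\]
converge vaguely to a measure $\nu_u$ and a vector measure $\mathbf j_u$. By \eqref{eqn-bounded}, $|\mathbf j_u|(Q)\le C|Q|^{1/2}\nu_u(\overline Q)^{1/2}$ for each open square $Q$.

The same bound holds for the distributional gradient of $u$. To see this, apply properties 1 and 2 to the segment $[x,x+t]$, where $t$ is a small vector, and integrate over $x\in Q$. An edge $e$ contributes only for $x$ in a set of area at most $2\ell(e)(|t|+2\ell(e))$. So
\[
\int_Q|u(x+t)-u(x)|\,dx\le C|t|\,|Q_t|^{1/2}\nu_u(Q_t)^{1/2},
\]
where $Q_t$ is the closed $|t|$-neighborhood of $Q$, and we let $t\to0$. Summing over fine grids of squares shows that $\nabla u$ and $\mathbf j_u$ are locally square integrable functions, with
\begin{equation}\label{eqn-L2}
\big(|\nabla u|^2+|\mathbf j_u|^2\big)\,dx\le C\,\nu_u .
\end{equation}

Now suppose that $u_n$ is harmonic in an open set $O$, and let $\phi\in C_c^1(O)$. From $\sum_e\nabla u_n(e)\nabla(\phi\circ\psi)(e)=0$ we get $\operatorname{div}\mathbf j_u=0$ in $O$. Let $\tilde u_n\to\tilde u$ be a second convergent sequence with locally bounded energy. Testing against $\tilde u_n\,\phi\circ\psi$ gives
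\begin{equation}\label{eqn-divcurl}
\lim_n\sum_e\phi(\psi(e^+))\nabla u_n(e)\nabla\tilde u_n(e)=-\int\tilde u\,\mathbf j_u\cdot\nabla\phi=\int\phi\,\mathbf j_u\cdot\nabla\tilde u .
\end{equation}
In particular $\nu_u=\mathbf j_u\cdot\nabla u\,dx$ in $O$. With \eqref{eqn-L2}, this yields
\begin{equation}\label{eqn-pointwise}
|\mathbf j_u|\le C|\nabla u|,\qquad |\nabla u|^2\le C\,\mathbf j_u\cdot\nabla u\qquad\text{a.e.\ in }O .
\end{equation}

\emph{Step 3: the matrix field.} Consider the discrete solutions in disks with rational center and radius, with the two coordinate functions as boundary data. Choose a subsequence along which all of them, and their fluxes, converge. Call the resulting countable family of limits $\mcl F$.

We claim that for a.e.\ $x$, the gradients at $x$ of the members of $\mcl F$ whose disks contain $x$ span $\R^2$. Otherwise they are all orthogonal to a measurable unit vector $\mathbf n(x)$, for $x$ in a set $E$ of positive area. Let $x_0\in E$ be a Lebesgue point of $\mathbf n\one_E$, and let $O$ be a small rational disk nearly centered at $x_0$. The limit $u$ in $O$ with boundary data $\mathbf n(x_0)\cdot x$ is a linear combination of two members of $\mcl F$. It satisfies $\int_O\nabla u=|O|\,\mathbf n(x_0)$ and $\int_O|\nabla u|^2\le C|O|$. Hence
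\[
|O|=\int_O\nabla u\cdot\big(\mathbf n(x_0)-\mathbf n\one_E\big)=o(|O|)
\]
as $O$ shrinks, which is a contradiction.

The bounds \eqref{eqn-pointwise} apply to all rational linear combinations of members of $\mcl F$, on the intersection of their disks. So for a.e.\ $x$ there is a unique matrix $A(x)$ with $\mathbf j_u(x)=A(x)\nabla u(x)$ for all $u\in\mcl F$ whose disks contain $x$. It is symmetric by \eqref{eqn-divcurl}, and uniformly elliptic by \eqref{eqn-pointwise}.

\emph{Step 4: general data.} Let $u$ be a subsequential limit of the discrete solutions for any admissible data. Applying \eqref{eqn-pointwise} to $u$ minus linear combinations of members of $\mcl F$ shows that $\mathbf j_u=A\nabla u$ a.e.\ in $U$. Thus $\operatorname{div}(A\nabla u)=0$ in $U$, and $u-\varphi\in H^1_0(U)$ by \eqref{eqn-L2}. This determines $u$, so the whole subsequence converges.

The energy of $u_n$ equals $\sum_e\nabla u_n(e)\nabla(\varphi_n\circ\psi)(e)$, summed over the edges with an endpoint in $\psi^{-1}(U_n)$. By \eqref{eqn-bounded}, the edges near $\partial U$ contribute negligibly. So the energy converges to $\int_UA\nabla u\cdot\nabla\varphi=\int_UA\nabla u\cdot\nabla u$.
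\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{prop-harmonic}
Every subsequence has a further subsequence which can be realized on one probability space so that a.s.\ the lengths $\ell_k$ tend to zero locally uniformly and, for all admissible data, the discrete solutions converge to the harmonic extension of $\varphi|_{\partial U}$ to $U$.
\end{prop}

\begin{proof}
Let $f$ be a chart of $I\in\mcl I$, let $O$ be a rational disk with closure in $\DD$, and let $\mathbf p\in\{(1,0),(0,1),(1,1)\}$. Consider the energy of the discrete solution in $f(O)$ with boundary data $\mathbf p\cdot f^{-1}$. Let $J$ be as in the proof of Lemma~\ref{lem-constant}. With high probability, all the vertices and edges involved in this problem have all their times in $J$. The energy can then be computed from the graph encoded by the letters in $J$, together with $f^{-1}\circ\eta$. Let $Y^n_I$ be the family of energies computed in this way, indexed by $f$, $O$ and $\mathbf p$. It is a function of $\mcl B^I$ and $X|_{nI}$.

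Take a subsequence as in Lemma~\ref{lem-constant}, along which $(h,\eta)$, the charts and the $Y^n_I$ also converge jointly in law. By the Skorokhod representation theorem, and after passing to a further subsequence, we may assume that the convergence is almost sure and that the events above hold for all large $n$. The hypotheses of Proposition~\ref{prop-H} then hold a.s. As before, the limits $Y_I$ satisfy the first hypothesis of Proposition~\ref{prop-01}.

Fix a realization, and let $A$ be a field given by Proposition~\ref{prop-H} along any further subsequence. By conformal invariance of the Dirichlet integral, the entry of $Y_I$ indexed by $(f,O,\mathbf p)$ is
\[
\min\Big\{\int_O\nabla u\cdot A^f\nabla u\ :\ u-\mathbf p\cdot y\in H^1_0(O)\Big\}.
\]
Divide by $|O|$, and let $O$ shrink to a Lebesgue point $y_0$ of $A^f$. The quotient converges to $\mathbf p\cdot A^f(y_0)\mathbf p$. The upper bound comes from the linear function. The lower bound comes from $\nabla u\cdot A^f\nabla u\ge2\,\mathbf p\cdot A^f\nabla u-\mathbf p\cdot A^f\mathbf p$, since the minimizer satisfies $\int_O\nabla u=|O|\mathbf p$ and $\int_O|\nabla u|^2\le C|O|$.

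Hence $A^f$ is a fixed measurable function of $Y_I$. In particular $A$ does not depend on the further subsequence, so the conclusion of Proposition~\ref{prop-H} holds along the whole subsequence. By Proposition~\ref{prop-01}, $A=a\Id$, and $a>0$ by ellipticity. The minimizers in Proposition~\ref{prop-H} are therefore harmonic.
\end{proof}

\section{Convergence of the random walk and the Tutte embedding}\label{sec-conclusion}

\begin{proof}[Proof of Theorem~\ref{thm-general}, assertion 1]
We start with the coupling of Section~\ref{sec-energy}, and fix a realization as in Proposition~\ref{prop-harmonic}. Let $v_n$ be vertices with $\psi(v_n)\to x$, and let $r>0$. Apply the proposition to the disks $D(\psi(v_n),r)$ and to all $\varphi\in C^1$. It shows that the position at which the walk from $v_n$ leaves this disk converges in law to the uniform distribution on $\partial D(x,r)$.

By the Markov property, the successive positions at which the walk has moved a distance $r$ converge in law to the corresponding positions for Brownian motion. Both curves are within $2r+o(1)$ of the polygons through these positions. The number of positions needed to leave a given bounded set is tight. Brownian motion leaves a closed disk immediately after hitting its boundary, so stopping at the exit time of a disk is a.s.\ continuous at a Brownian path. Letting $r\to0$, we see that the walk from $v_n$, stopped on leaving any given disk, converges in law to Brownian motion from $x$. Since the $v_n$ were arbitrary, the convergence is uniform in the starting point. Since the initial subsequence was arbitrary, assertion 1 holds in probability for this coupling, along powers of two.

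The conclusion is preserved if the embedding is changed by a tight family of complex affine maps, or by an error which tends to zero locally uniformly. For general $n$, write $n=bn'$ with $n'$ a power of two and $b\in[1,2)$, and use the coupling for $n'$ with time rescaled by $b$. This changes the embedding by a tight family of such maps, so it gives a coupling for which assertion 1 holds along all integers. Denote its continuum objects by $\mcl B'$ and $\eta'$. By Proposition~\ref{prop-coupling} and a union bound over the blocks of level $\bar k$, we have $n^{-1/2}Z_{n\cdot}-\mcl B'\to0$ locally uniformly in probability.

Now take any coupling as in the theorem, and realize it together with the previous one, with the same word $X'$. Then $\mcl B-\mcl B'\to0$ in probability. The normalized curve $\eta/\eta(1)$ is a measurable function of $\mcl B$, and $\mcl B'$ has the same law as $\mcl B$. By Lusin's theorem, $\eta/\eta(1)-\eta'/\eta'(1)\to0$ locally uniformly in probability. So assertion 1 holds for the given coupling.
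\end{proof}

The same comparison, with Proposition~\ref{prop-energy}, shows that in any such coupling
\begin{equation}\label{eqn-close}
\max_{|k|\le n}|\psi_n(v(k))-\eta(k/n)|\to0\quad\text{in probability.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-general}, assertion 2]
Let $D_*$ be the interior of $\eta([-1,1])$, which is a Jordan domain. Extend $\Phi$ continuously to $\CC$. By passing to subsequences, we may argue as though all convergence were almost sure.

A limit of rescaled $\sigma$-boundary times is a time $u$ at which $\mcl B^\sigma$ attains its infimum over $[-1,u]$ or over $[u,1]$. By (Q3) and \eqref{eqn-close}, there are angles $\theta_j\in[0,2\pi]$ such that, uniformly in $i<j$,
\begin{equation}\label{eqn-angles}
\psi_n(v_j)-\Phi^{-1}(e^{i\theta_j})\to0,\qquad \theta_i\le\theta_j+o(1).
\end{equation}

Consider the walk from a vertex of $V_n$, stopped at the boundary vertices. By \eqref{eqn-angles}, it does not stop before it comes within $o(1)$ of $\partial D_*$. By \eqref{eqn-close}, it stays within $o(1)$ of $\overline{D_*}$ until it stops. Brownian motion started on the boundary of a Jordan domain enters the exterior immediately. So by assertion 1, the image under $\psi_n$ of this stopped walk converges to Brownian motion stopped on $\partial D_*$, uniformly in the starting point.

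For the walk from $v(0)$, it follows that the angle $\theta_j$ of the vertex where it stops is asymptotically uniform. With \eqref{eqn-angles}, this gives $2\pi\mathfrak p_j-\theta_j\to0$ uniformly in $j$. Thus $\Phi_n-\Phi\circ\psi_n\to0$ uniformly on the boundary vertices. For any $v\in V_n$, the value $\Phi_n(v)$ is the expectation of $\Phi_n$ at the stopping position of the walk from $v$. Since $\Phi$ is harmonic in $D_*$ and continuous on its closure, $\Phi_n-\Phi\circ\psi_n\to0$ uniformly on $V_n$.

By \eqref{eqn-close}, this is the stated convergence of $\Phi_n(v(k))$, and it contains the convergence of the Peano curve. The convergence of the walk follows from conformal invariance of Brownian motion. Finally, apart from $o(n)$ vertices first visited before time $-n$, the elements of $V_n$ correspond to the letters $\hb$ in $(-n,n]$. By the ergodic theorem, these have asymptotic density $\PP(X'_0=\hb)$ in every macroscopic time interval. As $\eta$ is parametrized by $\mu_h$-mass, the vertex measures converge.
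\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-active}]
Condition (P) holds with $\gamma\le\sqrt2$ by \cite[Thms.~1.14 and 1.15]{GKMW}, and the mean coding length is finite by Theorem~\ref{thm-coding}. By symmetry, $\PP(X'_0=\hb)=1/4$. We apply Theorem~\ref{thm-general} to a coupling given by the Skorokhod representation theorem.
\end{proof}

\section{Open problems}\label{sec-open}

The following questions are not settled by the results above.

\begin{enumerate}
\item Prove the analog of Theorem~\ref{thm-active} for finite maps with the topology of the sphere. This seems to require a local limit theorem for the word conditioned to reduce to the empty word.
\item Our invariance principle holds modulo time change. Show that the walk, with its natural time parametrization, converges to Liouville Brownian motion.
\item Extend Theorem~\ref{thm-active} to circle packing and Riemann uniformization, as \cite{HY} does for the uniform spanning tree.
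\item Find the weakest condition on the coding length under which Theorem~\ref{thm-general} holds. Our proof needs the coupling error to be a small power of the scale, so it does not cover Fortuin--Kasteleyn words.
\item Prove the conjecture of \cite{KW} that active spanning trees on a Euclidean lattice converge to $\SLE_\kappa$.
\end{enumerate}

\end{document}
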